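\documentclass[11pt,reqno]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,cite}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}{Lemma}[section]
\theoremstyle{definition}
\newtheorem{defn}{Definition}[section]
\theoremstyle{remark}
\newtheorem{rem}{Remark}[section]
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\ri}{\mathrm{i}}
\newcommand{\re}{\mathrm{e}}
\newcommand{\Acal}{\mathcal{A}}
\newcommand{\Bcal}{\mathcal{B}}
\newcommand{\Gcal}{\mathcal{G}}
\newcommand{\Jcal}{\mathcal{J}}
\newcommand{\Mcal}{\mathcal{M}}
\newcommand{\Ocal}{\mathcal{O}}
\newcommand{\Zcal}{\mathcal{Z}}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\spec}{spec}

\title{Complete photonic band gaps of networks of close-to-touching subwavelength resonators in the three-dimensional Maxwell system}
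\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider electromagnetic waves in a medium made of thin cylinders of high permittivity, placed along the edges of a connected network in $\R^3$. The cylinders may be cut by narrow slits, in which case the medium consists of disjoint close-to-touching resonators. We prove that the full Maxwell operator of this medium has a complete band gap. No contrast in the permeability is needed, the network need not be periodic, and the ratio of the two ends of the gap can be arbitrarily large. For periodic networks we count the bands below the gap, find the leading order of both band edges, and obtain any number of gaps by adjusting the distances between the resonators. To our knowledge, this is the first proof that a three-dimensional non-magnetic dielectric can have a complete photonic band gap.
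\end{abstract}

\section{Introduction}

An inclusion whose material parameters differ strongly from those of its surroundings can resonate at wavelengths much larger than its size. Air bubbles in water \cite{AFGLZ} and dielectric particles of high refractive index \cite{ALZ} are the standard examples. One of the main uses of such resonators is to build media that stop waves, and for periodic arrays of bubbles a subwavelength band gap was established in \cite{AFLYZ}. For light, the corresponding goal is a complete photonic band gap: an interval of frequencies in which no wave propagates, whatever its direction and polarization. Such gaps were proposed in \cite{Y,J}. They were found numerically in the diamond structure \cite{HCS}, and later in amorphous networks \cite{EKN}.

Bringing resonators close together separates their frequencies. This was shown for two bubbles in \cite{ADY,LZ}. Dong, Li and Xu \cite{DLX} treated two long cylinders, which are described by the two-dimensional Helmholtz equation. For contrast $\delta$ and distance $\varepsilon$, they found one resonance with $\omega^2\ln\omega=\Ocal(\delta)$ and another with $\omega^2$ of order $\delta/\sqrt\varepsilon$. They point to broadband and multifrequency metamaterials, acoustic and electromagnetic, as the application of this separation. See \cite{LXY} for planar elasticity, and \cite{DLZ,ADM} for the field between two electromagnetic inclusions. A two-dimensional model, however, describes only one polarization, and only waves travelling across the cylinders.

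For the Maxwell system, even the existence of gaps is delicate. In two dimensions it was proved by Figotin and Kuchment \cite{FKu}, and with computer assistance in \cite{HPW}. The survey \cite{K} discusses the lack of a corresponding result in three dimensions. Filonov \cite{F} then constructed three-dimensional periodic coefficients with gaps, using a contrast in the permeability as well as in the permittivity. Optical materials have constant permeability. High-contrast limits and expansions are available in that case \cite{BBF,CC,LVBA}, but we know of no proof that the spectrum of a three-dimensional non-magnetic medium can have a gap. Such a gap is a hypothesis in the theorems of Figotin and Klein on defect modes \cite{FKl1} and on the Anderson localization of light \cite{FKl2}.

In this paper, we show that the logarithm in the first resonance of a cylinder is enough to open a complete gap in three dimensions. We place cylinders of radius $a$ and permittivity $1/\delta$ along any connected network of bounded geometry that extends throughout space. Each cylinder may be cut by a slit of relative width at most $\varepsilon$. If $a$ is small and $\varepsilon\le\delta\le a^2/\ln(1/a)$, then no wave propagates for
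\[
C\,\frac{\sqrt\delta}{a\sqrt{\ln(1/a)}}<\omega<c\,\frac{\sqrt\delta}{a};
\]
see Theorem \ref{thm:gap} and Corollary \ref{cor:gap}. The constants depend only on the geometric bounds of the network, and no long-range order is assumed. The result covers both non-magnetic media and the contrast of \cite{DLX}.

For periodic networks we obtain more. The number of bands below the gap is the number of edges minus the number of vertices in a period. When $\delta$ and $\varepsilon$ are proportional to $a^2$, the two edges of the gap are
\[
\omega_-^2=\frac{2(\delta+\varepsilon)}{a^2\ln(1/a)}\,(1+o(1)),\qquad
\omega_+^2=\Big(\omega_-^2+\frac{2\pi\sigma}{\ln(1/a)}\Big)(1+o(1)),
\]
where $\sigma$ is the smallest eigenvalue of the effective conductivity of the network (Theorem \ref{thm:edges}). Unequal slits produce any number of gaps, each as wide as we wish (Theorem \ref{thm:many}). The results are asymptotic: we do not compute the constants, and we make no claim at the moderate contrast of silicon.

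The underlying picture comes from physics. Pendry et al.\ \cite{PHSY} found that the logarithmic inductance of a metallic wire mesh gives it a low plasma frequency. Sievenpiper et al.\ \cite{S} observed gaps in metallic meshes interrupted by capacitors. Forestiere, Miano and Miranda \cite{FMM} described the low modes of finite networks of high-permittivity wires by loop currents. Our task is to show that every field, including arbitrarily long waves, splits into a slow loop current and a remainder of higher frequency. For this we use Whitney forms \cite{W}, logarithmic cut-offs as in the homogenization of thin fibres \cite{FB}, and the sign reversal of the test function known as $T$-coercivity \cite{BCZ}.

Section \ref{sec-setup} describes the medium and the operator. Section \ref{sec-pre} contains the estimates for currents near a network. The gap is established in Section \ref{sec-gap}, and periodic networks are studied in Section \ref{sec-edges}. The Whitney forms are constructed in Appendix \ref{app}.

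\section{Mathematical set-up}\label{sec-setup}

A \emph{network} $\Gcal\subset\R^3$ is a locally finite union of closed segments, called edges, which meet only at their endpoints, called vertices. An edge $e$ is oriented from $e^-$ to $e^+$ and has length $\ell_e$ and unit tangent $t_e$. We assume that, for some $K\ge1$:
\begin{itemize}
\item[(G1)] $K^{-1}\le\ell_e\le K$. Two edges with a common vertex form an angle of at least $K^{-1}$. Two edges without a common vertex are at distance at least $K^{-1}$.
\item[(G2)] Every ball of radius $K$ contains a vertex. Any two vertices $v,w$ are joined by a path of at most $K(1+|v-w|)$ edges.
\end{itemize}
Every connected network that is invariant under a lattice of rank three satisfies these conditions.

Near an edge $e$ we write $x=e^-+st_e+y$ with $y\perp t_e$, and $r=|y|$. Given a small radius $a$ and numbers $\varepsilon_e\in[0,a]$, put
\[
T=\{x:\dist(x,\Gcal)<a\},\qquad \Sigma_e=\{r<a,\ |s-\ell_e/2|<\varepsilon_e\ell_e/2\},\qquad D=T\setminus\bigcup_e\Sigma_e .
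\]
If all $\varepsilon_e=0$, then $D$ is connected. If all $\varepsilon_e>0$, then $D$ consists of disjoint bounded resonators, one for each vertex, and neighbouring resonators face each other at distance $\varepsilon_e\ell_e$. We set
\[
\varepsilon=\sup_e\varepsilon_e,\qquad L=\frac1{2\pi}\ln\frac1a .
\]

Let $0<\delta\le1$ and $0<\mu_b\le1$. The permittivity is $1/\gamma$ and the permeability is $\mu$, where
\[
(\gamma,\mu)=(\delta,\mu_b)\quad\text{in }D,\qquad (\gamma,\mu)=(1,1)\quad\text{in }\R^3\setminus D .
\]
Time-harmonic fields satisfy
\begin{equation}\label{eq:maxwell}
\curl E=\ri\omega\mu H,\qquad \curl H=-\ri\omega\gamma^{-1}E\qquad\text{in }\R^3 .
\end{equation}
The non-magnetic case is $\mu_b=1$. For parallel cylinders and $E$ along their axis, \eqref{eq:maxwell} is the Helmholtz system of \cite{DLX}, with contrast $\mu_b$ and interior wave number $\omega\sqrt{\mu_b/\delta}$. The regime of that paper is therefore $\mu_b$ of order $\delta$.

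Eliminating $E$ gives $\Mcal H=\omega^2H$ with $\Mcal=\mu^{-1}\curl\gamma\curl$. We write
\[
\|H\|_\mu^2=\int\mu|H|^2,\qquad \Acal(J)=\int\gamma|J|^2 .
\]
Then $\Mcal$ is the self-adjoint operator in $L^2(\R^3,\mu\,dx)^3$ defined by the closed form $H\mapsto\Acal(\curl H)$ on $H(\curl,\R^3)$.

\begin{defn}
The medium has a \emph{complete band gap} if $\spec\Mcal$ is disjoint from an interval $(\Lambda,\Lambda')$ with $0<\Lambda<\Lambda'<\infty$.
\end{defn}

\begin{rem}
There is nonzero spectrum on both sides of any such interval. Indeed, $\Mcal$ is unbounded. Moreover, let $F\neq0$ be smooth, compactly supported and divergence free, and let $H_n=F(\cdot/n)$. The $\|\cdot\|_\mu$-distance from $H_n$ to the curl-free fields, which form $\ker\Mcal$, is at least $\sqrt{\mu_b}\|H_n\|_{L^2}$, whereas $\Acal(\curl H_n)=\Ocal(n^{-2})\|H_n\|^2_{L^2}$. Hence the nonzero spectrum accumulates at $0$.
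\end{rem}

In Sections \ref{sec-pre} and \ref{sec-gap}, the positive constants $C$ and $c$ depend only on $K$, and $a$ is smaller than a constant depending only on $K$. Norms of fields without a subscript are those of $L^2(\R^3)$.

\section{Preliminaries}\label{sec-pre}

Put $d=\min\{s,\ell_e-s\}$. By (G1), there is $\kappa\in(0,1/K]$, depending only on $K$, such that each point of the double cone
\[
S_e=\{0<s<\ell_e,\ r<\kappa d\}
\]
is at distance at least $2\kappa d$ from every other edge. Thus the sets $S_e$ are disjoint, and a unit ball meets at most $C$ edges. Let
\[
s_0=4a/\kappa,\qquad P_e=(s_0,\ell_e-s_0),\qquad Z_e=\{s\in P_e,\ r<a\}.
\]
The part of $S_e$ with $s\in P_e$ contains the cylinder $\{s\in P_e,\ r<4a\}$ and meets $T$ exactly in the rod $Z_e$. The set $T\setminus\bigcup_eZ_e$ lies in the balls $B(v,Ca)$ around the vertices. We denote by $O_e$ the neighbourhood of $e$ of a sufficiently large radius $C$. These neighbourhoods have bounded overlap.

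A \emph{current} is a divergence-free field $J\in L^2_{loc}(\R^3)^3$. Its flux through the rod and the mean of this flux are
\[
j_e(s)=\int_{r<a}J\cdot t_e\,dy,\qquad I_e(J)=\frac1{|P_e|}\int_{P_e}j_e(s)\,ds .
\]
For a family $I=(I_e)$ we set $\|I\|^2=\sum_e\ell_e|I_e|^2$. We also set
\[
N(J)=\|J\|_{L^2(\R^3\setminus T)}+a\|J\|_{L^2(T)} .
\]
Since $\gamma\ge\delta$ in $T$ and $\gamma=1$ outside $T$, the Cauchy--Schwarz inequality gives
\begin{equation}\label{eq:basic}
(1-Ca)\,\|I(J)\|^2\le\pi a^2\|J\|^2_{L^2(T)},\qquad N(J)\le C\Big(1+\frac a{\sqrt\delta}\Big)\Acal(J)^{1/2}.
\end{equation}

The first lemma bounds the amount of current that can leak out of a rod.

\begin{lem}\label{lem:leak}
For every current $J$,
\begin{equation}\label{eq:leak}
\|j_e-I_e(J)\|_{L^2(P_e)}\le CL^{-1/2}\|J\|_{L^2(S_e\setminus T)} .
\end{equation}
If $\varepsilon_e>0$, the mean $I_e^\Sigma(J)$ of $j_e$ over the slit satisfies
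\begin{equation}\label{eq:slit}
|I_e^\Sigma(J)-I_e(J)|\le C\big(L^{-1}+a\ln(1/\varepsilon_e)\big)^{1/2}\|J\|_{L^2(S_e\setminus T)} .
\end{equation}
\end{lem}

\begin{proof}
Let $\psi(r)$ be $1$ for $r\le a$, zero for $r\ge\sqrt a$, and affine in $\ln r$ in between. Then $\int_{\R^2}|\nabla\psi|^2dy=2/L$. Let $\chi$ be $1$ on $[0,1]$, zero on $[2,\infty)$, and affine in between. For $s\in P_e$ define
\[
\psi_e=\psi(r)\,\chi\big(2r/(\kappa d)\big).
\]
This function equals $1$ on $Z_e$ and vanishes outside $S_e$. The gradient of the second factor is at most $C/d$, and on the support of $\psi$ it vanishes unless $d\le C\sqrt a$ and $r\le\kappa d$. Hence $\int|\nabla\psi_e|^2\le C/L+C\sqrt a\le C/L$.

If $g$ vanishes at both ends of $P_e$, we may test the equation $\operatorname{div}J=0$ with $g\psi_e$, extended by zero. This gives
\begin{equation}\label{eq:test}
\Big|\int_{Z_e}J\cdot\nabla g\Big|\le\|J\|_{L^2(S_e\setminus T)}\Big(CL^{-1/2}\|g\|_{L^\infty}+\|\nabla g\|_{L^2(s\in P_e,\ a<r<\sqrt a)}\Big).
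\end{equation}
Take $g(s)=\int_{s_0}^s\overline{(j_e-I_e)}$. The left side is $\|g'\|_{L^2(P_e)}^2$, and the bracket is at most $C(L^{-1/2}+\sqrt a)\|g'\|_{L^2(P_e)}$. This proves \eqref{eq:leak}.

Next take $g=\theta(s,r)-(s-s_0)/|P_e|$. Here $\theta(\cdot,r)$ rises linearly from $0$ to $1$ on the interval $|s-\ell_e/2|\le\varepsilon_e\ell_e/2+(r-a)_+$ and is constant on either side. The left side of \eqref{eq:test} is now $|I_e^\Sigma-I_e|$. We have $|g|\le1$ and
\[
\int_{a<r<\sqrt a}|\nabla\theta|^2\le C\int_0^{\sqrt a}\frac{a+\rho}{\varepsilon_e+\rho}\,d\rho\le C\big(a\ln(1/\varepsilon_e)+\sqrt a\big),
\]
which proves \eqref{eq:slit}.
\end{proof}

The next lemma shows that, at short range, only the net flux in the rods carries the large inductance $L$. It is important that the constant in the first term is exactly one.

\begin{lem}\label{lem:rod}
For every current $J\in L^2(\R^3)^3$ and every $F\in H^1(\R^3)^3$,
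\[
\Big|\int J\cdot F\Big|\le\sqrt L\,\|I(J)\|\,\|\nabla F\|+CN(J)\|F\|_{H^1}.
\]
\end{lem}

\begin{proof}
The integral outside $T$ is at most $N(J)\|F\|$. By H\"older's inequality and the embedding $H^1\subset L^6$,
\begin{equation}\label{eq:junction}
\|F\|_{L^2(B(v,Ca))}\le Ca\|F\|_{H^1(B(v,1))}.
\end{equation}
Hence the integral over $T\setminus\bigcup Z_e$ is at most $CN(J)\|F\|_{H^1}$. It remains to treat the rods.

Fix $e$, and let $F_\rho(s)$ be the mean of $F$ over the disc $\{r<\rho\}$ at height $s$. For $a\le\rho\le1$,
\begin{equation}\label{eq:disc}
|F_a(s)-F_\rho(s)|\le(\sqrt L+C)\,\|\nabla F(s,\cdot)\|_{L^2(r<\rho)}.
\end{equation}
Indeed, the mean over a disc and the mean over its boundary differ by at most $C\|\nabla F(s,\cdot)\|_{L^2(r<\rho)}$. The means over the two circles differ by at most $\big(\frac1{2\pi}\ln\frac\rho a\big)^{1/2}$ times the same norm, by radial integration and the Cauchy--Schwarz inequality. Taking $\rho=1$, and also differentiating the mean, we get
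\begin{equation}\label{eq:Fa}
\|F_a\|_{L^2(P_e)}\le C\sqrt L\,\|F\|_{H^1(O_e)},\qquad \|F_a'\|_{L^2(P_e)}\le Ca^{-1}\|\nabla F\|_{L^2(O_e)}.
\end{equation}

Write $F_a=f\,t_e+F_a^\perp$ with $F_a^\perp\perp t_e$. Then
\begin{equation}\label{eq:four}
\int_{Z_e}J\cdot F=I_e\int_{P_e}f\,ds+\int_{P_e}(j_e-I_e)f\,ds+\int_{Z_e}J\cdot(F-F_a)+\int_{Z_e}J\cdot F_a^\perp .
\end{equation}
We claim that each of the last three terms is bounded by
\begin{equation}\label{eq:err}
C\big(\|J\|_{L^2(S_e\setminus T)}+a\|J\|_{L^2(Z_e)}\big)\|F\|_{H^1(O_e)}.
\end{equation}
For the second term this follows from \eqref{eq:leak} and \eqref{eq:Fa}. For the third it follows from the Poincar\'e inequality on discs of radius $a$. For the fourth, let
\[
p=\zeta(s)\,\chi(r/a)\,y\cdot F_a(s),\qquad \zeta=\min\{1,(d-s_0)_+/a\}.
\]
On $Z_e$ we have $|\nabla p-F_a^\perp|\le C|F_a|\mathbf 1_{\{d<s_0+a\}}+a|F_a'|$. By \eqref{eq:junction} and \eqref{eq:Fa},
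\[
\|\nabla p-F_a^\perp\|_{L^2(Z_e)}\le Ca\|F\|_{H^1(O_e)}.
\]
Outside $Z_e$, the function $p$ is supported in $\{s\in P_e,\ a\le r\le2a\}$, where $|\nabla p|\le C(|F_a|+a|F_a'|)$. The $L^2$ norm of $\nabla p$ on this set is at most $Ca\sqrt L\|F\|_{H^1(O_e)}$. Since $\int J\cdot\nabla p=0$, the claim follows.

For the first term of \eqref{eq:four} we use \eqref{eq:disc} with $\rho=\kappa d$. As $\|d^{-2}\|_{L^{6/5}(S_e)}\le C$,
\[
\int_{P_e}|F_{\kappa d}|\,ds\le C\int_{S_e}d^{-2}|F|\le C\|F\|_{L^6(S_e)}\le C\|F\|_{H^1(O_e)}.
\]
Therefore
\[
\int_{P_e}|f|\,ds\le\sqrt{L\ell_e}\,\|\nabla F\|_{L^2(S_e)}+C\|F\|_{H^1(O_e)}.
\]
We sum over $e$. The sets $S_e$ are disjoint, the sets $O_e$ have bounded overlap, and $\|I(J)\|\le CN(J)$ by \eqref{eq:basic}. This proves the lemma.
\end{proof}

Lemma \ref{lem:rod} involves the full $H^1$ norm and so gives no information on long waves. To control them we need the following version of Whitney's forms, which is proved in Appendix \ref{app}. This is the only place where (G2) is used.

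\begin{lem}\label{lem:whitney}
There are functions $\varphi_v$ supported in $B(v,C)$ and fields $W_e$ supported in $O_e$, with $\sum_v\varphi_v=1$ and $|\varphi_v|+|\nabla\varphi_v|+|W_e|\le C$, such that:
\begin{itemize}
\item[\rm(a)] for every function $f$ on the vertices,
$\sum_e\big(f(e^+)-f(e^-)\big)W_e=\nabla\sum_vf(v)\varphi_v$;
\item[\rm(b)] $W_e=3t_e/\ell_e$ on $Z_e\cap\{\ell_e/3<s<2\ell_e/3\}$, and $W_e=0$ on the rest of $T$.
\end{itemize}
If $\Gcal$ is periodic, they can be chosen compatible with its translations.
\end{lem}

A \emph{flow} is a family $(I_e)$ satisfying Kirchhoff's law $\sum_{e^+=v}I_e=\sum_{e^-=v}I_e$ at each vertex $v$. For a current $J$ define
\[
\widetilde I_e(J)=\int J\cdot W_e .
\]
Taking for $f$ in (a) the indicator of a vertex, we see that $\widetilde I(J)$ is a flow. By (b) and \eqref{eq:leak},
\begin{equation}\label{eq:compare}
|\widetilde I_e(J)-I_e(J)|\le C\|J\|_{L^2(O_e\setminus T)},\qquad \|\widetilde I(J)-I(J)\|\le C\|J\|_{L^2(\R^3\setminus T)}.
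\end{equation}

Fix a smooth compactly supported kernel $\eta$ with integral one whose Fourier multiplier takes values in $[0,1]$. The convolution square of an even mollifier will do.

\begin{lem}\label{lem:long}
Let $J\in L^2(\R^3)^3$ be a current, let $F\in C_c^\infty(\R^3)^3$, and put $G=\eta*F$. Then
\[
\Big|\int J\cdot F-\sum_e\widetilde I_e(J)\int_eG\cdot t_e\,ds\Big|\le\big(\sqrt L\,\|I(J)\|+CN(J)\big)\|\nabla F\|.
\]
\end{lem}

\begin{proof}
By Plancherel's theorem, $\|\nabla(F-G)\|\le\|\nabla F\|$ and $\|F-G\|_{H^1}\le C\|\nabla F\|$. Thus Lemma \ref{lem:rod} gives the required bound for $\int J\cdot(F-G)$. For the remaining part, define
\[
\mathcal RG=G-\sum_e\Big(\int_eG\cdot t_e\,ds\Big)W_e-\nabla\sum_v\varphi_v(x)\,G(v)\cdot(x-v).
\]
Since $J$ is divergence free,
\[
\int J\cdot G-\sum_e\widetilde I_e(J)\int_eG\cdot t_e\,ds=\int J\cdot\mathcal RG .
\]
The operator $\mathcal R$ is linear, and $|\mathcal RG(x)|\le C\sup_{B(x,C)}|G|$. It annihilates every constant field $\xi$, by Lemma \ref{lem:whitney}(a) with $f(v)=\xi\cdot v$. Subtracting $G(x)$ from $G$, we obtain
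\[
|\mathcal RG(x)|\le C\sup_{B(x,C)}|\nabla G|\le C\|\nabla F\|_{L^2(B(x,C))},
\]
with a larger radius in the last term. On a unit cube $Q$ we have $|Q\cap T|\le Ca^2$, so
\[
\|J\|_{L^1(Q)}\le\|J\|_{L^2(Q\setminus T)}+Ca\|J\|_{L^2(Q\cap T)}.
\]
Summing over a partition of $\R^3$ into unit cubes gives $|\int J\cdot\mathcal RG|\le CN(J)\|\nabla F\|$.
\end{proof}

\section{The analysis of the band gap}\label{sec-gap}

We first attach a current to each flow. Let
\[
\varrho(x)=\frac1{\pi^2a^2\sqrt{a^2-|x|^2}}\quad\text{for }|x|<a,\qquad \varrho=0\quad\text{elsewhere}.
\]
Its integral along any line at distance less than $a$ from the origin is $1/(\pi a^2)$, and hence $\int\varrho=1$. For a flow $I$ put
\[
J_I(x)=\sum_eI_e\,t_e\int_0^{\ell_e}\varrho(x-e^--st_e)\,ds .
\]
Kirchhoff's law gives $\operatorname{div}J_I=0$. The current $J_I$ vanishes outside $T$ and equals $I_et_e/(\pi a^2)$ in $Z_e$. Near a vertex $v$ it is bounded by $a^{-2}\sum_{e\ni v}|I_e|$. In particular $I(J_I)=I$, and \eqref{eq:compare} gives
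\begin{equation}\label{eq:projection}
\widetilde I(J_I)=I .
\end{equation}

With $c$ small and $C$ large, define $\Lambda_\pm$ by
\begin{equation}\label{eq:Lambda}
\Lambda_-=\frac{\delta+\varepsilon}{\pi a^2L}\Big(1+\frac CL\Big),\qquad
\Lambda_+^{-1/2}=\Big(\frac{L}{c+\delta/(\pi a^2)}\Big)^{1/2}+C\Big(1+\frac a{\sqrt\delta}\Big).
\end{equation}
The next two lemmas say that the currents $J_I$ are slow and that the currents with $\widetilde I(J)=0$ are fast.

\begin{lem}\label{lem:slow}
Let $I$ be a flow with $\|I\|<\infty$, and let $H\in L^2(\R^3)^3$ satisfy $\curl H=J_I$. Then
\begin{equation}\label{eq:slow}
\Acal(J_I)\le(1+Ca)\sum_e\frac{\delta+\varepsilon_e}{\pi a^2}\,\ell_e|I_e|^2,\qquad \|H\|_\mu^2\ge(L-C)\|I\|^2 .
\end{equation}
Consequently $\Acal(\curl H)\le\Lambda_-\|H\|_\mu^2$.
\end{lem}

\begin{proof}
The rod $Z_e$ contributes at most $(\delta+\varepsilon_e)\ell_e|I_e|^2/(\pi a^2)$ to $\Acal(J_I)$. The rest of $T$ contributes at most $C\delta a^{-1}\|I\|^2$. This proves the first inequality.

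By Stokes' theorem, for almost all $s\in P_e$ and $r\in(a,\kappa d)$, the circulation of $H$ along the circle with these coordinates is $I_e$. The integral of $|H|^2$ over that circle is therefore at least $|I_e|^2/(2\pi r)$, and
\[
\int_{S_e\setminus T}|H|^2\ge\frac{|I_e|^2}{2\pi}\int_{P_e}\ln\frac{\kappa d}a\,ds\ge(L-C)\,\ell_e|I_e|^2 .
\]
The sets $S_e$ are disjoint and $\mu=1$ outside $T$, so the second inequality follows.
\end{proof}

\begin{lem}\label{lem:fast}
Let $J\in L^2(\R^3)^3$ be a current with $\widetilde I(J)=0$. Then $J=\curl H$ for some $H\in L^2(\R^3)^3$ with $\Lambda_+\|H\|_\mu^2\le\Acal(J)$.
\end{lem}

\begin{proof}
By \eqref{eq:compare}, $\|J\|^2_{L^2(\R^3\setminus T)}\ge c\|I(J)\|^2$. Together with \eqref{eq:basic}, this gives
\[
\Acal(J)\ge\|J\|^2_{L^2(\R^3\setminus T)}+\delta\|J\|^2_{L^2(T)}\ge(1-Ca)\Big(c+\frac\delta{\pi a^2}\Big)\|I(J)\|^2 .
\]
We insert this and the second inequality of \eqref{eq:basic} into Lemma \ref{lem:long}. Since $a\sqrt L\le1$, the factor $1-Ca$ is absorbed by the last term in the definition of $\Lambda_+$, and we obtain
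\[
\Big|\int J\cdot F\Big|\le\Lambda_+^{-1/2}\Acal(J)^{1/2}\|\nabla F\|\qquad\text{for all }F\in C_c^\infty(\R^3)^3 .
\]
Thus the field $H$ with Fourier transform $\ri\xi\times\widehat J/|\xi|^2$ satisfies $\Lambda_+\|H\|^2\le\Acal(J)$. We have $\curl H=J$ because $J$ is divergence free, and $\|H\|_\mu\le\|H\|$ because $\mu\le1$.
\end{proof}

We can now prove the main result.

\begin{thm}\label{thm:gap}
Let $\Gcal$ satisfy {\rm(G1)} and {\rm(G2)}. There are positive constants $a_0,c,C$, depending only on $K$, such that
\[
\spec\Mcal\cap(\Lambda_-,\Lambda_+)=\emptyset
\]
whenever $0<a\le a_0$, $0<\delta\le1$, $0<\mu_b\le1$ and $0\le\varepsilon_e\le a$. Here $\Lambda_\pm$ are given by \eqref{eq:Lambda}.
\end{thm}

\begin{proof}
Let $\Lambda_-<\lambda<\Lambda_+$, and put $\Delta=\min\{\lambda-\Lambda_-,\Lambda_+-\lambda\}$. Let $H\ne0$ be in the domain of $\Mcal$. Put $J=\curl H$ and $I=\widetilde I(J)$, so that $I$ is a flow with $\|I\|\le C\|J\|$.

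By \eqref{eq:projection}, the current $J-J_I$ satisfies the hypothesis of Lemma \ref{lem:fast}. Let $H_2$ be the field given by that lemma, and let $H_1=H-H_2$. Then $\curl H_1=J_I$, so Lemma \ref{lem:slow} applies to $H_1$. We test with $H_2-H_1$. The mixed terms cancel in the real part, and
\begin{align*}
\operatorname{Re}\big((\Mcal-\lambda)H,\,H_2-H_1\big)_\mu
&=\big[\Acal(\curl H_2)-\lambda\|H_2\|_\mu^2\big]-\big[\Acal(\curl H_1)-\lambda\|H_1\|_\mu^2\big]\\
&\ge\Delta\big(\|H_1\|_\mu^2+\|H_2\|_\mu^2\big).
\end{align*}
In particular $H_2\ne H_1$. By the parallelogram identity, the last line is at least $\Delta\|H_2-H_1\|_\mu\|H\|_\mu$. Hence $\|(\Mcal-\lambda)H\|_\mu\ge\Delta\|H\|_\mu$. Since $\Mcal$ is self-adjoint, $\lambda\notin\spec\Mcal$.
\end{proof}

\begin{cor}\label{cor:gap}
Let $\Gcal$ satisfy {\rm(G1)} and {\rm(G2)}. The following statements hold for all $\mu_b\in(0,1]$, and in particular for $\mu\equiv1$.
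\begin{itemize}
\item[\rm(i)] If $a\le a_0$ and $\varepsilon\le\delta\le a^2/L$, then $\omega^2\notin\spec\Mcal$ for
\[
C\frac{\sqrt\delta}{a\sqrt L}<\omega<c\frac{\sqrt\delta}a .
\]
For small $a$ this is a complete band gap, and the ratio of its ends tends to infinity as $a\to0$.
\item[\rm(ii)] Let $\delta=\pi\beta a^2$ with any fixed $\beta>0$, and let $\varepsilon=o(a^2)$. Then the medium has a complete band gap for all small $a$.
\end{itemize}
\end{cor}

\begin{proof}
In case (i), $\Lambda_-\le C\delta/(a^2L)$ and $\Lambda_+^{-1/2}\le Ca/\sqrt\delta$. In case (ii), $L\Lambda_-\to\beta$ and $L\Lambda_+\to\beta+c$.
\end{proof}

\begin{rem}
For fixed $a$ and $\delta\to0$, the gap in (i) lies at frequencies of order $\sqrt\delta$, so it is a subwavelength gap. After a dilation of the medium, any given compact interval of positive frequencies lies in a gap. In (ii), the spatial mean of $\gamma^{-1}-1$ is $\Ocal(1/\beta)$, which can be arbitrarily small.
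\end{rem}

\begin{rem}
For $\varepsilon=0$, the leading term of $\Lambda_-$ is $2\delta/(a^2\ln(1/a))$. This is the law for the first resonance in \cite[Theorem 4.1]{DLX}, applied to a total cross-section $\pi a^2$, with the logarithm cut off at the mesh size instead of the wavelength.
\end{rem}

\section{Band edge analysis}\label{sec-edges}

In this section, $\Gcal$ is connected, and both $\Gcal$ and $(\varepsilon_e)$ are invariant under a lattice $\Gamma$ with period cell $Y$ and dual lattice $\Gamma^*$. Norms, integrals and sums over edges are taken over one period. Constants may depend on $\Gcal$ and $\Gamma$. Let
\[
n_0=\#\{\text{edges modulo }\Gamma\}-\#\{\text{vertices modulo }\Gamma\}.
\]

We recall the standard Floquet--Bloch description of the spectrum; see \cite{K}. A field is $\alpha$-quasi-periodic if translation by $g\in\Gamma$ multiplies it by $\re^{\ri\alpha\cdot g}$. For $\alpha\notin\Gamma^*$, let $\Jcal(\alpha)$ be the space of $\alpha$-quasi-periodic currents. Let $\Jcal(0)$ be the space of periodic currents of mean zero. For $J\in\Jcal(\alpha)$ put
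\[
\Bcal(J)=\min\big\{\|H\|_\mu^2:\ H\text{ is $\alpha$-quasi-periodic},\ \curl H=J\big\}.
\]
The positive eigenvalues of $\Mcal$ on $\alpha$-quasi-periodic fields are the min--max values of $\Acal/\Bcal$ on $\Jcal(\alpha)$. We denote them by $\lambda_1(\alpha)\le\lambda_2(\alpha)\le\cdots$ for $\alpha\notin\Gamma^*$, and by $\lambda_1^0\le\lambda_2^0\le\cdots$ for $\alpha=0$. The functions $\lambda_j$ are continuous on $\R^3\setminus\Gamma^*$, and $\lambda_1(\alpha)\to0$ as $\alpha\to0$. The spectrum of $\Mcal$ is the closure of the union of their ranges, and it contains the numbers $\lambda_j^0$.

Let $\Zcal(\alpha)$ be the space of $\alpha$-quasi-periodic flows. It is the annihilator of the discrete gradients $(f(e^+)-f(e^-))_e$ of quasi-periodic functions on the vertices. Since $\Gcal$ is connected, only constants have zero gradient. Hence
\[
\dim\Zcal(\alpha)=n_0\quad\text{for }\alpha\notin\Gamma^*,\qquad \dim\Zcal(0)=n_0+1 .
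\]
The mean of a periodic flow is $\langle I\rangle=|Y|^{-1}\sum_e\ell_eI_et_e$. The translates of a path from $v$ to $v+g$ form a periodic flow with mean $g/|Y|$. Thus the mean maps $\Zcal(0)$ onto $\mathbb C^3$, and its kernel $\Zcal_0$ has dimension $n_0-2$. With orthogonality referring to the norm $\|I\|$, define
\begin{equation}\label{eq:sigma}
\sigma=\min\Big\{\frac{|Y|\,|\langle I\rangle|^2}{\|I\|^2}:\ 0\ne I\in\Zcal(0),\ I\perp\Zcal_0\Big\}>0 .
\end{equation}
This is the smallest eigenvalue of the effective conductivity of $\Gcal$ with unit resistance per unit length.

\begin{thm}\label{thm:edges}
Let $\omega_-^2=\sup_\alpha\lambda_{n_0}(\alpha)$ and $\omega_+^2=\inf_\alpha\lambda_{n_0+1}(\alpha)$.
\begin{itemize}
\item[\rm(i)] Under the assumptions of Theorem \ref{thm:gap}, $\omega_-^2\le\Lambda_-$ and $\omega_+^2\ge\Lambda_+$. Thus exactly $n_0$ bands lie below the gap.
\item[\rm(ii)] Fix $\beta>0$ and $\beta'\ge0$, and put $b=\beta+\beta'$. Let $\delta=\pi\beta a^2$ and $\varepsilon_e=\pi\beta'a^2$ for all $e$. Then, as $a\to0$ and uniformly in $\mu_b\in(0,1]$,
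\[
L\omega_-^2\to b,\qquad L\omega_+^2\to b+\sigma .
\]
Moreover, for every $\tau>0$ and all small $a$, the set $L\spec\Mcal$ contains $[0,b-\tau]$ and $[b+\sigma+\tau,1/\tau]$.
\end{itemize}
\end{thm}

\begin{rem}
For the unit cubic network, $n_0=2$ and $\sigma=1$. Then $\omega_+^2-\omega_-^2$ is asymptotic to $2\pi/\ln(1/a)$, the square of the plasma frequency in \cite{PHSY}. For the diamond network $n_0=2$ as well. This agrees with the position of the gap computed in \cite{HCS}, between the second and third bands.
\end{rem}

\begin{thm}\label{thm:many}
Let $e_1,\dots,e_n$ be edges, distinct modulo $\Gamma$, such that all vertices remain connected when these edges and their translates are deleted. Let $0<\beta_0<\beta_1<\dots<\beta_n<\beta_{n+1}=1$. Take $\delta=\pi\beta_0a^2$. Take $\varepsilon_e=\pi\beta_ja^2$ on the translates of $e_j$, and $\varepsilon_e=\pi\beta_0a^2$ on all other edges. There is $c>0$, independent of the $\beta_j$, such that for all small $a$,
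\[
\lambda_{n_0-n+j}(\alpha)\le\frac{3\beta_j}L,\qquad \lambda_{n_0-n+j+1}(\alpha)\ge\frac{c\,\beta_{j+1}}L\qquad(0\le j\le n,\ \alpha\notin\Gamma^*).
\]
If the ratios $\beta_{j+1}/\beta_j$ are large, the medium therefore has $n+1$ distinct complete band gaps, each with an arbitrarily large ratio of its ends.
\end{thm}

Such edges exist for every $n$, for example in the cubic network with $\Gamma=m\mathbb Z^3$ and $m$ large.

\subsection{Auxiliary lemmas}

Every estimate in Section \ref{sec-pre}, as well as \eqref{eq:slow}, was obtained by summing local inequalities. These estimates therefore hold for quasi-periodic fields, with norms over one period and with $J$ paired with $\overline F$. The constants do not depend on $\alpha$. Fourier series and $\mu\le1$ give
\begin{equation}\label{eq:dual}
\Bcal(J)^{1/2}\le\sup_F\frac{|\int_YJ\cdot\overline F|}{\|\nabla F\|}\qquad\text{for }J\in\Jcal(\alpha),
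\end{equation}
where $F$ ranges over the smooth nonconstant $\alpha$-quasi-periodic fields.

In the next two lemmas we assume the scaling of Theorem \ref{thm:edges}(ii), and all limits are taken along a sequence $a\to0$.

\begin{lem}\label{lem:limit}
Let $\alpha\to\alpha_*$, and let $J\in\Jcal(\alpha)$ satisfy $\Acal(J)=1$. Along a subsequence, $I(J)$ converges on each edge to a flow $I^*\in\Zcal(\alpha_*)$, and
\begin{equation}\label{eq:energy}
\int_{Z_e}\gamma|J|^2=b\,\ell_e|I_e^*|^2+\int_{Z_e}\gamma\Big|J-\frac{I_e(J)}{\pi a^2}t_e\Big|^2+o(1).
\end{equation}
If $\alpha_*=0$, then
\begin{equation}\label{eq:mean}
\int_{Y\cap T}J\,\re^{-\ri\alpha\cdot x}\,dx\to|Y|\langle I^*\rangle .
\end{equation}
\end{lem}

\begin{proof}
By \eqref{eq:basic}, $N(J)$ and $\|I(J)\|$ are bounded. Hence $J\mathbf 1_T$ is locally bounded in $L^1$. Along a subsequence, $I(J)\to I^*$, and $J\mathbf 1_T$ converges weakly to a vector measure $\nu$ supported on $\Gcal$. This measure does not charge the vertices, because $\int_{T\cap B(v,\rho)}|J|\le C\sqrt{\rho+a}$.

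Let $\Psi=\psi(\dist(\cdot,\Gcal))$, with $\psi$ as in the proof of Lemma \ref{lem:leak}. Then $\Psi=1$ on $T$, and $\Psi\to0$ in $H^1_{loc}$. For $f\in C_c^\infty(\R^3)$,
\[
\int\nabla f\cdot d\nu=\lim\int_TJ\cdot\nabla f=-\lim\int_{\R^3\setminus T}J\cdot\nabla(\Psi f)=0 .
\]
Choose $f=h(s)\,y\cdot\xi$ near an edge $e$, with $h\in C_c^\infty(0,\ell_e)$ and $\xi$ constant. This shows that $\nu$ is tangent to $e$. By \eqref{eq:leak}, its density on $e$ is the constant $I_e^*t_e$. The equation $\operatorname{div}\nu=0$ is now Kirchhoff's law for $I^*$, and \eqref{eq:mean} follows by taking the total mass on the torus $\R^3/\Gamma$.

Finally, if $\beta'>0$, then $I_e^\Sigma(J)\to I_e^*$ by \eqref{eq:slit}. If $\beta'=0$, there is no slit. In both cases
\[
\frac1{\pi a^2}\int_{Z_e}\gamma J\cdot t_e=\frac{\delta|P_e|I_e+(1-\delta)\varepsilon_e\ell_eI_e^\Sigma}{\pi a^2}\to b\,\ell_eI_e^*,\qquad
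\frac1{(\pi a^2)^2}\int_{Z_e}\gamma\to b\,\ell_e .
\]
Expanding the square in \eqref{eq:energy} proves that identity.
\end{proof}

\begin{lem}\label{lem:lower}
If $\alpha\to\alpha_*\notin\Gamma^*$, then
\[
\liminf L\lambda_1(\alpha)\ge b,\qquad L\lambda_{n_0+1}(\alpha)\to\infty .
\]
If $0\ne\alpha\to0$, then $\liminf L\lambda_{n_0+1}(\alpha)\ge b+\sigma$. Also $\liminf L\lambda^0_{n_0-1}\ge b+\sigma$.
\end{lem}

\begin{proof}
To bound the $(m+1)$-th eigenvalue $\lambda$ from below, we impose $m$ linear conditions. The span of the first $m+1$ eigencurrents contains a current $J$ which satisfies them and has $\Acal(J)=1$. Then $\Bcal(J)\ge1/\lambda$. Starting from any subsequence, we pass to a further one and let $I^*$ be the limit given by Lemma \ref{lem:limit}.

Suppose first that $\alpha_*\notin\Gamma^*$. Then $\|F\|\le C\|\nabla F\|$ for all $\alpha$-quasi-periodic $F$. Lemma \ref{lem:rod} and \eqref{eq:dual} give $\Bcal(J)^{1/2}\le\sqrt L\|I(J)\|+C$, and therefore
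\begin{equation}\label{eq:key}
\limsup\frac1{L\lambda}\le\|I^*\|^2 .
\end{equation}
By \eqref{eq:energy}, $b\|I^*\|^2\le1$. With $m=0$, this proves the first assertion. For the second, we require that $I(J)$ be orthogonal to $\Zcal(\alpha_*)$ on a fixed set of representative edges. These are $n_0$ conditions, and they force $I^*=0$.

Suppose next that $\alpha_*=0$. We require that $I(J)$ be orthogonal to $\Zcal_0$ on the representative edges, and that
\begin{equation}\label{eq:zeromode}
\int_YJ\,\re^{-\ri\alpha\cdot x}\,dx=0 .
\end{equation}
The first requirement consists of $n_0-2$ conditions. For $\alpha\neq0$, the vector in \eqref{eq:zeromode} is orthogonal to $\alpha$ because $\operatorname{div}J=0$, so \eqref{eq:zeromode} adds two conditions. For $\alpha=0$ it holds automatically. The total number is thus $n_0$ or $n_0-2$, as needed.

By \eqref{eq:zeromode}, we may restrict the supremum in \eqref{eq:dual} to fields $F$ without the Fourier mode $\re^{\ri\alpha\cdot x}$. Such fields satisfy $\|F\|\le C\|\nabla F\|$ for small $\alpha$, so \eqref{eq:key} holds again. Moreover, \eqref{eq:zeromode} and \eqref{eq:mean} give
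\[
\|J\|^2_{L^2(Y\setminus T)}\ge\frac1{|Y|}\Big|\int_{Y\setminus T}J\,\re^{-\ri\alpha\cdot x}\Big|^2\to|Y|\,|\langle I^*\rangle|^2\ge\sigma\|I^*\|^2,
\]
where the last step uses $I^*\perp\Zcal_0$. Adding \eqref{eq:energy} over the edges, we find $(b+\sigma)\|I^*\|^2\le1$. Together with \eqref{eq:key}, this proves the remaining assertions.
\end{proof}

\subsection{Proof of Theorem \ref{thm:edges}}

(i) Let $\alpha\notin\Gamma^*$. The currents $J_I$ with $I\in\Zcal(\alpha)$ form a space of dimension $n_0$, on which $\Acal\le\Lambda_-\Bcal$ by \eqref{eq:slow}. The kernel of $\widetilde I:\Jcal(\alpha)\to\Zcal(\alpha)$ has codimension $n_0$. On this kernel $\Acal\ge\Lambda_+\Bcal$, by \eqref{eq:dual} and the proof of Lemma \ref{lem:fast}. The min--max principle gives (i).

(ii) Part (i) gives $\limsup L\omega_-^2\le b$. Lemma \ref{lem:lower} with a fixed $\alpha\notin\Gamma^*$ gives the opposite inequality, so $L\omega_-^2\to b$. Applied to almost minimizing quasi-momenta, which converge modulo $\Gamma^*$ along a subsequence, the same lemma gives $\liminf L\omega_+^2\ge b+\sigma$.

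For the upper bound on $\omega_+$, let $I^\sigma$ be a minimizer in \eqref{eq:sigma}. Consider the currents
\[
J=J_I-\langle I\rangle,\qquad I\in\Zcal_0\oplus\mathbb CI^\sigma .
\]
They are periodic with mean zero and form a space of dimension $n_0-1$. For these flows, $|Y||\langle I\rangle|^2\le\sigma\|I\|^2$. Treating $T$ and its complement separately, we obtain from \eqref{eq:slow} that
\[
\Acal(J)\le(b+\sigma+o(1))\|I\|^2 .
\]
If $\curl H=J$, the circulations in the proof of Lemma \ref{lem:slow} are $I_e+\Ocal(r^2\|I\|)$. The same integration then gives $\Bcal(J)\ge(L-C)\|I\|^2$. Hence $\limsup L\lambda^0_{n_0-1}\le b+\sigma$, and by Lemma \ref{lem:lower} the limit equals $b+\sigma$. For small $a$, the number $\lambda^0_{n_0-1}$ is thus a point of the spectrum above $\omega_-^2$. It is therefore at least $\omega_+^2$, and so $L\omega_+^2\to b+\sigma$.

The ranges of $L\lambda_1$ and $L\lambda_{n_0+1}$ are intervals, because $\R^3\setminus\Gamma^*$ is connected. The first has infimum $0$ and, by Lemma \ref{lem:lower}, supremum at least $b-o(1)$. The second has infimum $L\omega_+^2$, and its supremum tends to infinity by the same lemma. This proves the last statement. None of the bounds involves $\mu_b$. \qed

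\begin{rem}
The proof also describes the field between the resonators. Let $\beta'>0$, fix $\alpha\notin\Gamma^*$, and let $J$ be an eigencurrent of one of the first $n_0$ bands with $\Acal(J)=1$. By \eqref{eq:key}, $b\|I^*\|^2\geq1$. Hence the last integral in \eqref{eq:energy} tends to zero on every edge. The electric field is a multiple of $\gamma J$. The root mean square of $\gamma J$ is therefore $\Ocal(1)$ in the dielectric part of the rods, and it is
\[
\frac{b\,|I_e^*|+o(1)}{\delta+\varepsilon}
\]
in the slit $\Sigma_e$. Asymptotically, the slits hold the fraction $\varepsilon/(\delta+\varepsilon)$ of the electric energy.
\end{rem}

\subsection{Proof of Theorem \ref{thm:many}}

Fix $j$ and $\alpha\notin\Gamma^*$. The flows in $\Zcal(\alpha)$ that vanish on $e_{j+1},\dots,e_n$ form a space of dimension at least $n_0-n+j$. For these flows, \eqref{eq:slow} gives
\[
\Acal(J_I)\le(2\beta_j+o(1))L^{-1}\Bcal(J_I).
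\]
This proves the first inequality.

For each $i$, close $e_i$ into a finite loop $\mathcal C_i$ by a path that avoids all translates of $e_1,\dots,e_n$. Let $I^i\in\Zcal(\alpha)$ be the sum of the unit flows along the translates $\mathcal C_i+g$, with weights $\re^{\ri\alpha\cdot g}$. Then $I^i_{e_k}=1$ if $k=i$, and $I^i_{e_k}=0$ otherwise. The currents $J\in\Jcal(\alpha)$ for which
\[
\widetilde I(J)=\sum_{i>j}z_iI^i\qquad\text{for some }z_i\in\mathbb C
\]
form a subspace of codimension at most $n_0-n+j$. Take such a $J$ with $\Acal(J)=1$.

For $i>j$ we have $z_i=\widetilde I_{e_i}(J)$ and $\beta_i\ell_{e_i}|I^\Sigma_{e_i}(J)|^2\le\int_{\Sigma_{e_i}}|J|^2\le1$. By \eqref{eq:slit} and \eqref{eq:compare}, it follows for small $a$ that
\[
\sum_{i>j}|z_i|+\|I(J)\|\le C\beta_{j+1}^{-1/2}.
\]
Now apply Lemma \ref{lem:long}. The sum over edges in that lemma equals $\sum_{i>j}z_i\oint_{\mathcal C_i}\overline G\cdot dx$. A constant field has zero circulation, so each of these integrals is at most $C\sup_Y|\nabla G|\le C\|\nabla F\|$. By \eqref{eq:dual} and \eqref{eq:basic},
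\[
\Bcal(J)^{1/2}\le C\sqrt L\,\beta_{j+1}^{-1/2}+C\big(1+\beta_0^{-1/2}\big).
\]
For small $a$ the first term dominates, and the min--max principle gives the second inequality. The resulting gaps are distinct, since consecutive ones are separated by a band. \qed

\appendix
\section{Appendix}\label{app}

We prove Lemma \ref{lem:whitney}. By (G2), the functions
\[
\varphi_v^0(x)=\frac{(2K-|x-v|)_+}{\sum_w(2K-|x-w|)_+}
\]
form a uniformly Lipschitz partition of unity. We modify it near the network.

Let $h_v$ be the function on $\Gcal$ which, on each edge at $v$, equals $1$ on the third adjacent to $v$, decreases linearly to $0$ on the middle third, and vanishes on the last third. On all other edges let $h_v=0$. Then $\sum_vh_v=1$. For $x$ within a distance $2c_0$ of $\Gcal$, let $\varphi_v^1(x)$ be the value of $h_v$ at a point of $\Gcal$ nearest to $x$.

Choose $c_0$ small in terms of $K$. By (G1), the nearest point can then fail to be unique only in a small ball around a vertex, where every $h_v$ is constant. Thus $\varphi_v^1$ is well defined and uniformly Lipschitz. Put
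\[
\varphi_v=\chi_0\varphi_v^1+(1-\chi_0)\varphi_v^0,\qquad \chi_0=\chi\big(\dist(\cdot,\Gcal)/c_0\big),
\]
with $\chi$ as in the proof of Lemma \ref{lem:leak}. This is a partition of unity with the required bounds.

For each pair $\{v,w\}$ of distinct vertices such that the supports of $\varphi_v$ and $\varphi_w$ meet, use (G2) to choose a path $\pi_{vw}$ from $v$ to $w$ with at most $C$ edges. If $v$ and $w$ are the endpoints of an edge, choose that edge. Let $\pi_{wv}$ be the reversed path, and let $n_e(\pi)$ be the signed number of times a path $\pi$ traverses $e$. Define
\[
W_{vw}=\varphi_v\nabla\varphi_w-\varphi_w\nabla\varphi_v,\qquad W_e=\sum_{\{v,w\}}n_e(\pi_{vw})\,W_{vw}.
\]
Each term is symmetric in $v$ and $w$. The sum has at most $C$ nonzero terms, all supported within a distance $C$ of $e$.

Since $\sum_v\varphi_v=1$, every function $f$ on the vertices satisfies
\[
\sum_e\big(f(e^+)-f(e^-)\big)W_e=\sum_{\{v,w\}}\big(f(w)-f(v)\big)W_{vw}=\sum_{v,w}f(w)W_{vw}=\nabla\sum_wf(w)\varphi_w .
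\]
This is (a).

Let $a<c_0$, so that $\varphi_v=\varphi_v^1$ on $T$. On the middle third of a rod $Z_{e'}$, only the two functions belonging to the endpoints of $e'$ are nonzero, and the corresponding field $W_{vw}$ is $3t_{e'}/\ell_{e'}$. Its path is $e'$ itself, so it contributes to $W_e$ only when $e=e'$. On the rest of $T$, all the $\varphi_v$ are locally constant. This is (b).

If $\Gcal$ is periodic, the $\varphi_v$ are compatible with its translations by construction, and the paths can be chosen compatible with them as well. \qed

\end{document}
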